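\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ot}{\tilde O}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\age}{\mathrm{age}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\Solve}{\textsc{Solve}}

\title{Weighted Matching, $f$-Factors, and Shortest Undirected Paths\\ in Near-Quadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a multigraph with $n$ vertices, $m$ edges, integer edge weights of magnitude at most $W$, and degree demands $f$ that sum to $\phi$. We give a Las Vegas algorithm that finds a maximum weight $f$-factor in time $\Ot(m+n\phi)$, with polylogarithmic dependence on $W$. This improves the $\Ot(W\phi^\omega)$ bound of Gabow and Sankowski. As a function of $n$ and $\phi$ it is optimal for multigraphs, up to logarithmic factors. In particular a maximum weight perfect matching of a general graph can be found in time $\Ot(n^2)$, which is near-linear for dense graphs. The previous bounds were $\Ot(m\sqrt n)$ and $\Ot(Wn^\omega)$. Single-source distances in an undirected graph with conservative weights can also be found in time $\Ot(n^2)$.
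\end{abstract}

\section{Introduction}

Weighted matching and weighted $f$-factors are central problems of combinatorial optimization. On bipartite graphs they are flow problems and can be solved in almost-linear time \cite{CKL}. On dense general graphs with polynomially large weights, the best bound for matching has stood at $\Ot(n^{2.5})$ since the work of Gabow and Tarjan \cite{GT}. This paper lowers it to $\Ot(n^2)$.

Let $G=(V,E)$ be a multigraph with $n$ vertices and $m$ edges, and let $f$ assign a positive integer to each vertex. An \emph{$f$-factor} is a set of edges in which every vertex $v$ has degree $f(v)$. A \emph{$b$-matching} is the variant in which an edge may be used any number of times. We write $\phi$ for the sum of the demands, so $n\le\phi$. Weights are integers of magnitude at most $W$, and parallel edges may have different weights. The notation $\Ot$ hides factors polynomial in $\log(m\phi W)$. Gabow and Sankowski \cite{GS} find a maximum weight $f$-factor in time $\Ot(W\phi^\omega)$ after reading the input, where $\omega$ is the exponent of matrix multiplication. We prove the following.

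\begin{theorem}\label{thm:main}
A randomized algorithm finds a maximum weight $f$-factor of a multigraph, or reports that none exists, in expected time $\Ot(m+n\phi)$. Its answer is always correct.
\end{theorem}

Restarting long runs makes the bound hold with high probability. Taking $f\equiv1$ gives maximum weight perfect matching in time $\Ot(n^2)$. Taking $\min\{b(u),b(v)\}$ copies of each edge $uv$ gives maximum weight $b$-matching in time $\Ot(n\phi)$. Section~\ref{sec:paths} obtains time $\Ot(n^2)$ for single-source distances in undirected graphs with negative edges but no negative cycle, where \cite{GS} has $\Ot(Wn^\omega)$. One of the open problems of \cite{GS} asks for time $O(\phi^{\omega-1}n)$ for unweighted $f$-factors. Up to logarithmic factors, Theorem~\ref{thm:main} meets this bound even with weights.

The term $n\phi$ is necessary. Let $n$ be even and $f\equiv k$, and take $k$ copies of every edge of the complete graph. Give one random copy weight $1$ and all others weight $0$. Every maximum $f$-factor contains that copy, and finding it requires reading $\Omega(n^2k)=\Omega(n\phi)$ weights.

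\begin{center}
\begin{tabular}{|l|l|}\hline
Time & Author\\\hline
$O(n(m+n\log n))$ & Gabow (1990), see \cite{G18}\\
$\Ot(m\sqrt n)$ & Gabow, Tarjan (1991) \cite{GT}; Duan, Pettie, Su (2018) \cite{DPS}\\
$\Ot(Wn^\omega)$ & Cygan, Gabow, Sankowski (2012) \cite{CGS}\\
$\Ot(n^2)$ & this paper\\\hline
\end{tabular}

\smallskip
{\bf Table 1:} Maximum weight perfect matching in general graphs.

\bigskip
\begin{tabular}{|l|l|}\hline
Time & Author\\\hline
$\Ot(W\phi^\omega)$ & Gabow, Sankowski (2013) \cite{GS}\\
$O(\phi(m+n\log n))$ & Gabow (2018) \cite{G18}\\
$\Ot(mn^{2/3})$, simple graphs & Duan, He, Zhang (2020) \cite{DHZ}\\
$\Ot(m\sqrt\phi)$ & Gabow (2020) \cite{G20}\\
$\Ot(m+n\phi)$ & this paper\\\hline
\end{tabular}

\smallskip
{\bf Table 2:} Maximum weight $f$-factors in general graphs.
\end{center}

The unweighted problem has advanced very recently. Li, Li and Zhang \cite{LLZ} find a maximum cardinality matching in time $n^{2+o(1)}$. A preprint of OpenAI \cite{OAI} gives time $m^{1+o(1)}$, also for unweighted $f$-factors of simple graphs. Neither result covers weights. The reduction of \cite{Pet} from weighted to cardinality matching makes $W$ calls, and it does not apply to perfect matching. For bipartite graphs, near-linear time on dense weighted instances is due to van den Brand et al.\ \cite{BLN}; see \cite{HJS} for a combinatorial almost-linear algorithm on dense graphs. We do not reach almost-linear time at all densities. For matching, Theorem~\ref{thm:main} improves the known bounds when $m\ge n^{3/2+\Omega(1)}$.

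Our algorithm is a scaling version of Edmonds' primal-dual method \cite{Ed}. A scale makes $\Ot(\phi)$ augmentations and dual adjustments. Each can be given only $\Ot(n)$ time, which is too little to read the graph. Three ideas make this work.

$\bullet$ The search samples the edges whose slack is about to change, and adjusts the duals as soon as the samples contain nothing useful. It therefore overlooks some tight edges and violates their constraints. But these edges are outnumbered by edges whose slack rises, and an exponential potential keeps every violation logarithmic.

$\bullet$ Sampling needs estimates of all slacks, and these are expensive to maintain if slacks oscillate. When many edges at one vertex approach tightness together, we accept them all as tight by raising a \emph{tolerance} of that vertex. The growth of the search forest pays for the error. With this rule the estimates need only $\Ot(n\phi)$ updates.

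$\bullet$ Blossoms inherited from the previous scale are the classic obstacle to scaling. We cut the edges that leave them in two, solve each blossom recursively, and then reconcile the two halves of every cut edge.

Several ingredients come from earlier work. The closest is \cite{LLZ}, which builds on the balancing method of Li \cite{Li}. Sampling from a cut with a logarithmic potential that pays for unhelpful edges appears in \cite{LLZ}. So does the idea of ignoring blossoms larger than about $n/d$ when $d$ augmentations remain. There the sampling weights are auxiliary variables, whereas here they must follow the duals of the weighted problem. Our blossoms and search steps are a form of those of Goldberg and Karzanov \cite{GK} and Gabow \cite{G18}. Giving up the duals of large blossoms and treating small ones separately follows \cite{DPS}. The bound on dual adjustments is in the style of \cite{GT}, and the exponential potential is that of the multiplicative weights method. Nonuniform tolerances recall the weighted push-relabel algorithm of \cite{BBST}.

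\paragraph*{Organization of the paper}
Sections~\ref{sec:defs} and~\ref{sec:sampling} give notation and the sampling tool. Section~\ref{sec:blossoms} develops blossoms and searches from first principles. Section~\ref{sec:glue} presents the fast search and is the core of the paper. Section~\ref{sec:solve} adds scaling and recursion to prove Theorem~\ref{thm:main}. Section~\ref{sec:paths} treats shortest paths, and Section~\ref{sec:open} lists open problems.

\section{Problem definitions}\label{sec:defs}

We negate the weights and minimize. An \emph{instance} $(G,f,c)$ consists of a loopless multigraph, nonnegative integer demands $f$, and integer costs $c$. It may contain \emph{half-edges}, which have only one end. Two edges are \emph{parallel} if they have the same set of ends. We write $\delta(X)$ for the set of edges with exactly one end in $X$, including half-edges, and $\oplus$ for symmetric difference. A function applied to a set denotes the sum of its values. An instance is \emph{feasible} if it has an $f$-factor, and then $\OPT$ is the minimum cost of one.

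The problem of Theorem~\ref{thm:main} reduces to a feasible instance. To remove the loops at $v$, keep the $\lfloor f(v)/2\rfloor$ cheapest, or all of them if there are fewer. Say $k$ are kept. Replace them by vertices $v',v''$ of demand $k$, by $k$ edges $vv'$ carrying the costs of the loops, and by $k$ copies each of $vv''$ and $v'v''$ of cost $0$. A factor uses equally many edges $vv'$ and $vv''$, so this models the loops. Next add $f(v)$ half-edges of cost $2f(V)W+1$ at every vertex $v$. An optimum uses one of these only if the input has no $f$-factor. Both $n$ and $\phi$ grow by constant factors.

In recursive calls $\Ot$ still refers to the original input. Section~\ref{sec:solve} shows that all numbers have at most $\xi=O(\log W+\log^2\phi)$ bits, so an arithmetic operation takes time $\Ot(1)$.

\section{Sampling preliminaries}\label{sec:sampling}

The \emph{volume} of a vertex set is the sum of its degrees. A graph is an \emph{$\alpha$-expander} if every set with at most half the total volume has at least $\alpha$ times its volume in boundary edges. We use the following result, which rests on \cite{SW}.

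\begin{theorem}[Bernstein et al.\ {\cite[Theorem 4.3 and its proof]{BBN}}]\label{thm:exp}
Let a simple graph on $\nu$ vertices, initially empty, undergo $\mathrm{poly}(\nu)$ edge insertions and deletions chosen by an adaptive adversary. With probability $1-1/\mathrm{poly}(\nu)$ one can explicitly maintain a partition of its edges into $\alpha$-expanders, for $\alpha=1/\mathrm{polylog}\,\nu$, in amortized time $\mathrm{polylog}\,\nu$ per update. Each vertex lies in $\mathrm{polylog}\,\nu$ of the expanders.
\end{theorem}

The next lemma is a variant of the cut sampler of \cite{LLZ}.

\begin{lemma}\label{lem:sampler}
In this setting let each vertex have one of three colors, and let recoloring a vertex also be an update. With the same guarantees one can implicitly maintain a multiset $S$ of edges that contains every bichromatic edge, such that $|S|$ is at most $2/\alpha$ times the number of bichromatic edges. Reporting $|S|$ and drawing a uniform element of $S$ take time $\mathrm{polylog}\,\nu$.
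\end{lemma}

\begin{proof}
In each expander choose a color of maximum volume. Put an edge into $S$ once for each end that has another color. Each of the other two color classes has at most half the volume, so its volume is at most $1/\alpha$ times its boundary. This bounds $|S|$. For each expander and color, keep the vertices in a search tree weighted by degree. Keep the expanders in a search tree weighted by their contribution to $|S|$.
\end{proof}

\section{Blossoms and searches}\label{sec:blossoms}

\subsection{States and duality}

To \emph{cut} an edge $uv$ is to replace it by half-edges at $u$ and $v$, its \emph{halves}, whose costs sum to $c(uv)$. Let $F$ be an $f$-factor of a graph in which some edges have been cut. If $F$ contains both halves of an edge or neither, we \emph{merge} them back into one edge. Otherwise we give the two halves a common second end, called a \emph{joint}. A joint is not a vertex, and its halves no longer count as half-edges. Joints play the role of free vertices in matching. Feasibility and $\OPT$ refer to the uncut instance.

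A \emph{node} is a vertex, a joint, or a blossom as defined below. We identify it with the set of vertices and joints it contains. Its \emph{size} is its number of vertices. It is \emph{open} if it contains a joint, and \emph{closed} otherwise. Put $\epsilon(e)=-1$ for $e\in F$ and $\epsilon(e)=1$ for $e\notin F$. An edge $e\in\delta(X)$ has a \emph{sign} at the node $X$,
\[
\chi(X,e)=\begin{cases}
\epsilon(e)&\text{if $X$ is a vertex,}\\
-1&\text{if $X$ is a blossom and $e$ is its base,}\\
1&\text{otherwise.}
\end{cases}
\]

\begin{definition}\label{def:blossom}
A \emph{blossom} $B$ is the union of $q\ge2$ disjoint nodes $X_0,\dots,X_{q-1}$, its \emph{children}, joined in a cycle by $q$ distinct \emph{cycle edges}. The two cycle edges at the \emph{apex} $X_0$ have equal signs there. The two at any other child have opposite signs there. $B$ has at most one \emph{base}. This is an edge of $\delta(B)\cap\delta(X_0)$ whose sign at $X_0$ is opposite to that of the cycle edges. If $X_0$ is a blossom whose base lies in $\delta(B)$, then that edge is the base of $B$.
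\end{definition}

By induction an open node has only positive signs: only its apex can be open, and it has no base. In particular it contains exactly one joint. The base of a child other than the apex is a cycle edge. This gives the following property of nested blossoms $B'\subseteq B$:
\begin{equation}\label{eq:inherit}
\chi(B',e)=\chi(B,e)\qquad\text{for every } e\in\delta(B')\cap\delta(B).
\end{equation}

A \emph{state} consists of $F$, its joints, a laminar family of blossoms, and an integer dual $y(X)$ for every node, with $y\ge0$ on blossoms. There are at most $n$ blossoms. The \emph{slack} of an edge is
\[
s(e)=\epsilon(e)c(e)-\sum_{X:\,e\in\delta(X)}\chi(X,e)\,y(X).
\]
A state is \emph{exact} if all slacks are nonnegative and all cycle edges have slack $0$. Let $Z(v)$ be the sum of the duals of the blossoms containing $v$. The \emph{age} of a joint $j$ is $y(j)$ plus the duals of the blossoms containing $j$. For an edge set $J$ let $\chi(X,J)$ be the sum of $\chi(X,e)$ over $e\in J\cap\delta(X)$. Summing the definition of slack gives
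\begin{equation}\label{eq:identity}
c(F\oplus J)-c(F)=s(J)+\sum_X y(X)\,\chi(X,J).
\end{equation}

\begin{lemma}\label{lem:dual}
Let $F^*$ be an $f$-factor of the uncut instance, viewed as containing both halves or neither at each joint. Then $c(F^*)\ge c(F)+\sum_j\age(j)+s(F\oplus F^*)$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:identity} to $J=F\oplus F^*$. A vertex has $\chi(v,J)=0$, and so has even degree in $J$. A joint has degree $1$ in $J$, so $\chi(j,J)=1$. Hence $|J\cap\delta(B)|$ is even for a closed blossom and odd for an open one. A closed blossom has at most one negative sign, so $\chi(B,J)\ge0$. An open blossom has none, so $\chi(B,J)\ge1$.
\end{proof}

\subsection{The steps of a search}

A search maintains a forest on some of the maximal nodes. The roots are open. Every other forest node is closed and has an \emph{entry edge} from its parent. A forest node has a label $\sigma(X)=\pm1$, with $\sigma=1$ at the roots. The remaining maximal nodes are \emph{unlabeled} and have $\sigma=0$. An end of $e\in\delta(X)$ at a maximal node $X$ is \emph{out} if $\sigma(X)\chi(X,e)=1$, and \emph{in} if this product is $-1$. Every forest edge is out at the parent and in at the child, which determines the labels. A blossom is \emph{outer} if $\sigma=1$ and \emph{inner} if $\sigma=-1$. The only edge that can be out at an inner blossom is its base.

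An edge is \emph{eligible} if it has an out end and no in end. An eligible edge $e$ with an out end at $X$ is \emph{processed} by one of three steps.

\smallskip
\emph{Grow.} If the other end lies in an unlabeled closed node, add that node as a child of $X$.

\emph{Shrink.} If the other end lies in the same tree, make the fundamental cycle of $e$ an outer blossom. Its apex is the nearest common ancestor, and its base is the entry edge of the apex, if any. Both cycle edges are out at the apex, while at any other child one is in and one is out. So Definition~\ref{def:blossom} holds.

\emph{Augment.} Otherwise $e$ is a half-edge, or leads to another tree or to an unlabeled open node. Apply Lemmas~\ref{lem:flip} and~\ref{lem:merge} below. This ends the search.
\smallskip

Let $e\in\delta(B)$ be an edge other than the base, with its end in the child $X_i$. If $i\ne0$, the \emph{route} of $e$ leaves $X_i$ by the cycle edge whose sign there is opposite to that of $e$, and follows the cycle to $X_0$. If $i=0$ the route is $X_0$ alone, with one exception. Call $e$ \emph{exceptional} if $X_0$ is a vertex and the sign of $e$ there is opposite to that of the cycle edges. The route is then the whole cycle. A search has two more steps.

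\smallskip
\emph{Expand.} Let $B$ be inner, with $y(B)=0$ and entry edge $e$. If $e$ is exceptional, make it the base, so that $B$ becomes outer. Otherwise discard $B$, put the route of $e$ in its place in the forest, and leave the other children unlabeled. In both cases the old base of $B$ remains out.

\emph{Dual step.} Provided every inner blossom has a positive dual, add $\sigma(X)$ to $y(X)$ for each maximal node $X$.
\smallskip

Grow, shrink and expand steps change no slack. A dual step preserves the slack of forest edges and cycle edges. It lowers the slack of exactly the eligible edges, by $1$ or $2$. A node that exists at the start of a search is grown at most once and expanded at most once, and outer blossoms are never expanded. So a search has $O(n)$ grow, shrink and expand steps.

To \emph{flip} an edge is to change its membership in $F$ and negate all its signs. This negates its slack and affects no other slack.

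\begin{lemma}\label{lem:flip}
In an augment step let $R$ consist of $e$ and the forest paths from its ends to the roots. One can flip $R$ together with some cycle edges so that all vertex degrees are preserved and all blossoms satisfy Definition~\ref{def:blossom}. Exactly one half is flipped at the joint of each open node on $R$, and no other half at a joint is flipped.
\end{lemma}

\begin{proof}
A \emph{passage} through a closed node is a pair of its boundary edges with opposite signs. A passage through an open node is a single boundary edge. $R$ forms a passage through every maximal node it meets. We show by induction that a passage can be extended inside its node. There is nothing to do at a vertex or joint.

A passage through a blossom $B$ consists of a non-base edge $e'$, at a child $X_i$, together with the base if $B$ is closed. Add the edges of the route of $e'$. If $e'$ is not exceptional we get a passage through every child on the route, and we recurse. If $e'$ is exceptional the same holds, except that the vertex $X_0$ meets four flipped edges, two of each sign. In either case, after the flip the cycle edges have equal signs at $X_i$ and opposite signs at every other child. The sign of $e'$ at $X_i$ is opposite to theirs. So $X_i$ is the new apex and $e'$ is the new base.
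\end{proof}

The one or two joints of the lemma are now \emph{resolved}. Their halves agree on membership in $F$, and have opposite signs at the joint.

\begin{lemma}\label{lem:merge}
The halves $h,h'$ of a resolved joint $j$ can be merged into one edge $e$ so that we again have a state. No other slack changes, and $s(e)\ge s(h)+s(h')$. If $e$ is a cycle edge, then so were $h$ and $h'$, and equality holds.
\end{lemma}

\begin{proof}
At a node containing just one end of $e$, let $e$ inherit the sign of the corresponding half. A blossom containing both ends loses its base if that base was $h$ or $h'$. The terms in $y(j)$ cancel. So $s(e)-s(h)-s(h')$ is the sum of $y(B)(\chi(B,h)+\chi(B,h'))$ over the blossoms $B$ that contain both ends but not $j$. Each term is nonnegative.

It remains to repair the cycle when $j$ is a child of a blossom $B$. After the flip $j$ is not the apex. If $B$ has at least three children, $e$ replaces $h,j,h'$ in the cycle, and the above sum is empty. Otherwise the apex contains both ends of $e$. It is then a blossom with the same boundary and base as $B$. Add $y(B)$ to its dual and let it replace $B$.
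\end{proof}

A \emph{port} is a pair $(v,\epsilon)$ with $v\in V$ and $\epsilon=\pm1$. An edge $e$ at $v$ uses the port $(v,\epsilon(e))$. For an edge that is not a base, whether its end is out depends only on the port, and we call the port itself out. Such a port belongs to a labeled vertex or an outer blossom, so it stays out for the rest of the search.

\subsection{Exact searches}

The last few joints will be resolved in the classical way.

\begin{lemma}\label{lem:exact}
Given an exact state of a feasible instance with $\Ot(1)$ joints, a search resolves at least one of them in time $\Ot(m+n^2)$. It changes each cost by at most $1$ and leaves an exact state. In a sequence of such searches, the number of dual steps is at most the initial value of $\OPT-c(F)-\sum_j\age(j)$ plus the number of cost changes.
\end{lemma}

\begin{proof}
Use one root. Repeatedly make, all at once, as many dual steps as keep slacks and blossom duals nonnegative. Then either an inner blossom has dual $0$, and we expand it, or an eligible edge has slack at most $1$. In the latter case change its cost to make the slack $0$, and process it. No edge is processed twice.

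Fix a factor $F^*$ that is initially optimal. By Lemma~\ref{lem:dual}, $c(F^*)-c(F)-\sum_j\age(j)$ is nonnegative. A dual step lowers it by $1$, a cost change alters it by at most $1$, and by \eqref{eq:identity} an augmentation preserves it. This bounds the dual steps and shows that the search ends with an augmentation.

Each of the $O(n)$ events may use $\Ot(n)$ time. So we update the duals directly, and we scan the initial bases and the halves at joints. The other edges are examined when one of their ports becomes out. All out ports lower slacks at the same rate. So for each port that is not out it suffices to record its best edge to an out port. Edges between two out ports are kept in one heap, and half-edges at out ports in another. Entries that are no longer eligible are discarded when they reach the top.
\end{proof}

\section{Resolving the joints}\label{sec:glue}

Consider a feasible instance with $n\ge2$. Fix integers $g(v)\ge f(v)+1$, put $N=g(V)$, and assume there are at most $6nN$ edges. Let $K=\Ot(1)$ be a power of two and let $\ell=\lceil\log_2N\rceil$. Let $L$ and $A$ be the least powers of two with
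\[
L\ge128\,\ell,\qquad A\ge C_0N\ell^2,
\]
where $C_0$ is a large absolute constant. Put $\beta=\lceil\log_2(24nNA)\rceil$.

Each vertex has a \emph{tolerance} $\tau(v)$. It is a power of two, is initially $8$, and never decreases. Let $\tau(e)$ be the sum of the tolerances of the vertex ends of $e$. The procedure also changes some costs. Let $P$ be the sum of the absolute values of these changes, and put
\[
\Err=P+2\sum_v g(v)\,(\tau(v)+\beta+2).
\]

\begin{proposition}\label{prop:glue}
Suppose we are given a state in which all ages are $0$, all blossoms have size at most $n/K$, every edge has $s(e)\ge-\tau(e)$, and every cycle edge has $s(e)\le\tau(e)$. Suppose also that when the halves at joints are treated as independent half-edges, every $f$-factor costs at least $\OPT-2A$. Then in expected time $\Ot(nN)$ we can find new costs, new tolerances and a state such that
\begin{enumerate}
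\item[(i)] there are at most $2LK$ joints, and all blossoms have size at most $n/K$;
\item[(ii)] every edge has $s(e)\ge-\tau(e)-\beta$, and every cycle edge has $s(e)\le\tau(e)+\beta$;
\item[(iii)] $\Err\le A/2$;
\item[(iv)] each value $|y(v)|+Z(v)$ has grown by at most $A$.
\end{enumerate}
\end{proposition}

\subsection{The procedure}

We make searches as long as the number $d$ of joints exceeds $2LK$. Note that $d\le N$, since every joint has a half in $F$. For a power of two $D$, \emph{epoch $D$} consists of the searches that start with $D/2<d\le D$. There are at most $\ell$ epochs. Epoch $D$ uses the parameters
\[
a=\min\{D/4,\;nLK\},\qquad k=Ln/a,\qquad \lambda=nD/N .
\]
Since $D\ge4LK$ we have $a\ge LK$ and $k\le n/K$.

\paragraph*{Large blossoms}
A blossom is \emph{large} if its size exceeds $k$. Fewer than $a/L$ maximal blossoms are large. A large blossom created by a shrink step is \emph{transient}. All other blossoms, including the given ones, are \emph{solid}. Solid blossoms have size at most $n/K$.

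The dual gained by a large blossom is provisional. Whenever a dual step increments $y(B)$ for a large $B$, it also increments a counter $p(B)$, which is $0$ at the start of the search. Define
\[
\hat s(e)=s(e)+\sum\{p(B): e\in\delta(B),\ e\text{ is not the base of }B\},\qquad r(e)=\hat s(e)+\tau(e).
\]
Thus $\hat s\ge s$, with equality on the cycle edges of solid blossoms. An edge is \emph{admissible} if $\hat s(e)\le\tau(e)$. Only admissible edges will be processed.

Every search ends with a \emph{clean-up}. If the search augments, this comes after the flip and before the merges. For each $B$ subtract $p(B)$ from $y(B)$. If $B$ has a base $\eta$, add $\epsilon(\eta)p(B)$ to $c(\eta)$. Then reset $p$ to $0$ and discard the transient blossoms, whose duals are now $0$. The clean-up preserves $\hat s$, and afterwards $s=\hat s$.

The \emph{drift} of an end of $e\in\delta(X)$ at a maximal node $X$ is $\sigma(X)\chi(X,e)$, except that it is $0$ if $X$ is a large outer blossom and $e$ is not its base. A dual step lowers $\hat s(e)$ by the sum of the drifts of its ends. Call $e$ \emph{forward} if $\hat s(e)$ would fall, \emph{backward} if it would rise, and \emph{moving} in either case. A forward edge is eligible.

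\paragraph*{Bundles}
An edge is \emph{plain} if it joins two vertices that lie in no common solid blossom, and it is not the base of any blossom. A plain edge $e=uv$ with $\epsilon(e)=\epsilon$ satisfies
\[
\hat s(e)=\epsilon\,c(e)-Y(u,\epsilon)-Y(v,\epsilon),\quad\text{where}\quad Y(v,\epsilon)=\epsilon\,y(v)+\sum_{B\ni v}\bigl(y(B)-p(B)\bigr).
\]
The drift of a port is the amount by which a dual step raises its value $Y$. A \emph{bundle} is a nonempty set consisting of all plain edges with the same two ports. There are at most $n^2$ bundles, and the edges of a bundle move together. The \emph{head} of a bundle is an edge of least $\hat s$. We apply the terms above, and the values $\hat s$ and $r$, to a bundle through its head. The \emph{load} of a bundle is the sum of $2^{-r(e)}$ over its edges with $r(e)<0$.

To \emph{refresh} a bundle is to record two values. The first is its \emph{level} $t$, the largest power of two not exceeding $\max\{r,1\}$. The second is its load rounded down to a power of two, or $0$. Bundles with the same record form a \emph{class}. A bundle is refreshed whenever its edge set or the tolerance of one of its ends changes. We call these refreshes \emph{forced}.

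Each class has a sampler (Lemma~\ref{lem:sampler}) on a graph with a left and a right copy of each port. A bundle between $u<v$ joins the left copy of its port at $u$ to the right copy of its port at $v$. Left copies are colored by their drift and right copies by its negative. The bichromatic edges are then exactly the moving bundles. We add isolated vertices so that $\nu=4N\xi$.

\paragraph*{Stars}
The \emph{center} of a forward bundle is its out end. If both ends are out, it is the end whose maximal node has greater size, with ties broken by vertex number. Given a vertex $u$ and a level $t$, call $v$ a \emph{target} if a forward bundle with center $u$ and $\hat s\le4t$ joins $u$ to $v$. The pair $(u,t)$ is \emph{heavy} if $\tau(u)<4t$ and there are at least $4t\lambda g(u)$ targets. A forward bundle is \emph{useful} if it is admissible, or if its center and recorded level form a heavy pair.

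At the start of a search, order the vertices so that every blossom is an interval. A \emph{star step} for a heavy pair $(u,t)$ sets $\tau(u)=4t$, which makes the bundles to the targets admissible. For each unlabeled node that contains targets, it processes the edge from $u$ to the median target in that node. Then for each target that was already labeled, it processes the edge from $u$, unless both ends now lie in one node. These edges are still eligible, because out ports stay out.

\paragraph*{The search}
The roots are the maximal nodes that contain the $a$ joints of least age. The search repeats the following \emph{round} until it augments or has made $A/D$ dual steps.

\begin{enumerate}
\item While some maximal blossom with dual $0$ is inner or unlabeled, expand it or discard it, respectively.
\item Repeat the first of the following actions that applies.
\begin{enumerate}
\item If a forward edge that is not plain has $\hat s\le2$, process it.
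\item Draw $\lceil C_1\alpha^{-1}\log\nu\rceil$ fresh samples from each class. If one is an admissible forward bundle, process its head.
\item If one of these samples is useful, make the star step for its center and level.
\item Otherwise go to Step 3.
\end{enumerate}
\item Make a dual step. From the multiset $S$ of each class, of level $t$, draw $\lceil C_1|S|(\log\nu)/t\rceil$ samples. Then refresh all the sampled bundles.
\end{enumerate}

Here $C_1$ is a large constant. Step 1 ensures that every inner blossom has a positive dual in Step 3. We stop the procedure if it exceeds the time bound of Lemma~\ref{lem:time}, so it makes $\mathrm{poly}(\nu)$ operations.

\begin{lemma}\label{lem:good}
With probability at least $1/2$, all samplers are correct and the following hold just before every dual step.
\begin{enumerate}
\item[(S1)] A bundle of recorded level $t$ has $t/2\le\max\{r,1\}\le5t/2$, and its recorded load is up to date.
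\item[(S2)] In each class, at most $1/200$ of the moving bundles are useful.
\end{enumerate}
\end{lemma}

\begin{proof}
Whatever the history, Step 3 misses a given moving bundle of level $t$ with probability at most $\nu^{-C_1/t}$. So the chance that it is missed in $\lceil t/4\rceil$ successive moves is at most $\nu^{-C_1/4}$. If this never happens, bundles of level $t\le4$ are always up to date. For the others, $r$ has changed by less than $t/2$ since the last refresh, so the load was and remains $0$. This gives (S1).

If (S2) fails for a class, each sample from it is useful with probability at least $\alpha/400$. Then Step 2(d) is reached with probability $\nu^{-\Omega(C_1)}$. A union bound completes the proof.
\end{proof}

In the next four lemmas we assume that these events hold.

\subsection{Bounding the violations}

\begin{lemma}\label{lem:violation}
As long as at most $A$ dual steps have been made, every edge has $r(e)\ge-\beta$, and condition (ii) holds between searches.
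\end{lemma}

\begin{proof}
Call an edge \emph{structural} if it is a forest edge, a cycle edge, or the edge being processed. Define
\[
\mu(e)=\begin{cases}\max\{0,\,-r(e),\,s(e)-\tau(e)\}&\text{if $e$ is structural,}\\ \max\{0,\,-r(e)\}&\text{otherwise,}\end{cases}
\qquad \Psi=\sum_e2^{\mu(e)}.
\]
Initially $\mu=0$ and $\Psi\le6nN$.

\smallskip\noindent{\bf Claim.} \emph{$\mu(e)$ increases only in a dual step in which $e$ is plain and forward. A newly merged edge has $\mu=0$.}
\smallskip

An edge becomes structural only by being processed, and then $s\le\hat s\le\tau(e)$. Raising a tolerance cannot increase $\mu$. A flipped edge is structural, and its new value of $-\hat s$ is at most its new value of $-s$, which is its old $s$. The only edges that stay structural after the clean-up are cycle edges of solid blossoms. They have $s=\hat s$, so a flip preserves their $\mu$. In a dual step, structural edges keep $s$ and are not forward. A forward edge that is not plain has $\hat s>2$ by Step 2(a), so it keeps $\mu=0$. This proves the first assertion. Halves at joints are never plain, so they always have $\mu=0$. The second assertion now follows from Lemma~\ref{lem:merge}.

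Consider a dual step. A plain edge with $r<0$ has $s\le\hat s<0$, so $\mu=-r$. If it is backward, $2^\mu$ at least halves. For a forward edge, $2^\mu$ at most quadruples. Hence $\Psi$ increases by at most
\[
18nN+3\,(\text{total load of forward bundles})-\tfrac12\,(\text{total load of backward bundles}),
\]
where the first term covers the edges with $r\ge0$. In a class of positive load every forward bundle is admissible, hence useful. By (S2), the backward bundles of the class outnumber the forward ones by a factor of at least $199$. By (S1), their loads agree within a factor of $2$. So the last two terms have a nonpositive sum. After at most $A$ dual steps we have $\Psi\le24nNA\le2^\beta$, and so $\mu\le\beta$.
\end{proof}

\subsection{Bounding the tolerances and the dual steps}

\begin{lemma}\label{lem:stars}
A search in epoch $D$ increases $\sum_vg(v)\tau(v)$ by $O(N\ell/D)$.
\end{lemma}

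\begin{proof}
A star step with $q$ targets increases the sum by at most $4t\,g(u)\le q/\lambda$. So it suffices to show that the star steps of a search have $O(n\ell)$ targets in total. A star step that ends in an augmentation has at most $n$ targets. Consider the targets of the other star steps.

\smallskip\noindent{\bf Case} \emph{the target is labeled.} Its maximal node is united with that of the center, which is at least as large. The target has an out port, so its maximal node never gets smaller during the search. Thus a vertex is a target of this kind at most $\ell$ times.

\smallskip\noindent{\bf Case} \emph{the target is unlabeled.} Say that a grow step \emph{pins} the vertex at which its edge enters the new node. An inner blossom contains no pinned vertex except possibly the end of its entry edge. When it is expanded, this end stays in a forest node with the same entry edge. By induction, unlabeled nodes contain no pinned vertex.

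The \emph{gap} of an unpinned vertex is the maximal interval of unpinned vertices that contains it. An unlabeled node existed at the start of the search, so it is an interval and lies in one gap. Pinning its median target splits that gap. So at least half of the targets in the node are pinned or have their gap at least halved. This happens to a vertex at most $\ell+1$ times.
\end{proof}

\begin{lemma}\label{lem:steps}
Epoch $D$ has at most $26A/a$ dual steps and at most $2D$ searches. There are at most $A$ dual steps in all, and $\Err\le A/2$ throughout.
\end{lemma}

\begin{proof}
We show by induction that every search starts with $\sum_j\age(j)\le3A$. This is clear for the first search. Assume it for all searches up to the current one. We derive the stated bounds up to the end of this search. In this proof, ages exclude provisional amounts. They are therefore nonnegative and never decrease.

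When a search of epoch $D$ starts, at least $D/4$ joints are at least as old as every root. So the roots have age at most $12A/D$. The search adds at most $A/D$ to these ages, and changes no other age. Earlier epochs had larger $D$. So no age exceeds $13A/D$ in this epoch, and the ages gain at most $13A$ in total. Fewer than $a/L\le a/2$ roots are large, so each dual step contributes at least $a/2$ to this gain. Hence the epoch has at most $26A/a$ dual steps. At most $D$ of its searches augment, and at most $26D/a\le D$ do not.

Since $a\ge L$, there are at most $26\ell A/L\le A/4$ dual steps in all. A dual step increments fewer than $a/L$ counters $p(B)$, so likewise $P\le26\ell A/L\le A/4$. By Lemma~\ref{lem:stars}, $\sum_vg(v)\tau(v)=O(N\ell^2)$, with a constant independent of $C_0$. Also $\beta=O(\ell+\log C_0)$. So $\Err\le A/2$ when $C_0$ is large enough.

Now apply Lemma~\ref{lem:dual} at the end of the search, with $F^*$ optimal for the initial costs. By hypothesis, the current costs satisfy $c(F^*)-c(F)\le2A+P$. At most $2f(v)$ edges of $F\oplus F^*$ meet $v$. So Lemma~\ref{lem:violation} gives $s(F\oplus F^*)\ge-(\Err-P)$. Therefore $\sum_j\age(j)\le2A+\Err\le3A$, which completes the induction.
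\end{proof}

\subsection{The running time}

\begin{lemma}\label{lem:time}
The procedure takes time $\Ot(nN)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:steps} there are $O(N)$ searches and $\Ot(N)$ rounds. Loads are at most $2^\beta$, so there are $\Ot(1)$ classes. Also $a=\Ot(n)$. We divide the work into three parts.

\smallskip\noindent\emph{The forest.} This takes time $\Ot(n)$ per round. The joints are kept in a heap ordered by age. Blossoms that exist at the start of the search are represented by intervals, and new ones by set merging. We recompute all duals and drifts after Step 1. During Step 2 a vertex can only become labeled, then join an outer blossom, and then join a large one. So its drifts, and its colors in the samplers, change $O(1)$ times.

Step 2(a) concerns the $O(n)$ bases, the $2a$ halves at root joints, and the remaining half-edges and halves at unlabeled maximal joints. Keep the edges of the last group in one heap per port. Their order does not change in a dual step, and only the top of each heap matters. This leaves $\Ot(n)$ candidates. Each is examined after Step 1 and whenever the drift of one of its ends changes.

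The tests of Step 2(c) take time $\Ot(n)$, by scanning the bundles at each sampled center. They are followed by a dual step or a star step. A star step at least doubles a tolerance, so there are $O(n\log A)$ star steps in all. Each takes time $\Ot(n)$ apart from the forest changes already counted.

\smallskip\noindent\emph{Forced refreshes.} For each pair of ports, keep the non-base edges in a search tree ordered by cost. A refresh then takes time $\Ot(1)$, using $\beta$ rank queries for the load. A search changes the base status or the membership in $F$ of $O(n)$ edges. A star step forces $O(n)$ refreshes.

A pair of vertices is switched off when it enters a common solid blossom, and switched on when it no longer lies in one. A new solid blossom has size at most $k$ and lasts for the rest of the search. So a search switches off at most $nk$ pairs. Over epoch $D$ this is at most $2DLn^2/a=\Ot(n^2+nD)$ pairs. The number switched on exceeds the number switched off by at most $n^2$. Hence there are $\Ot(nN)$ forced refreshes, counting creations and removals of bundles.

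\smallskip\noindent\emph{Sampled refreshes.} For a dual step let $U$ be the sum of $1/t$ over the moving bundles, where $t$ is the recorded level. Step 3 draws $\Ot(1+U)$ samples. So it remains to bound the sum of $U$ over all dual steps.

Let $U_0$ be the contribution to $U$ of the forward bundles that are not useful. Suppose such a bundle has center $u$ and level $t$. It is not admissible, so (S1) gives $\tau(u)<\hat s<4t$. As $(u,t)$ is not heavy, there are fewer than $4t\lambda g(u)$ targets. So there are fewer than $8t\lambda g(u)$ such bundles. Each level therefore contributes at most $8\lambda N=8nD$ to $U_0$. Also $U_0\le n^2$. Thus $U_0=\Ot(na)$, and by Lemma~\ref{lem:steps} the values $U_0$ sum to $\Ot(nN)$.

Let $\theta(r)=-\ln r$ for $r\ge1$ and $\theta(r)=1-r$ for $r\le1$. Let $\Theta$ be the sum of $\theta(r)$ over all bundles. By (S1), a dual step raises the term of a forward bundle by at most $12/t$, and lowers the term of a backward bundle by at least $1/(5t)$. By (S2), the forward bundles contribute at most $U/200+U_0$ to $U$. So $\Theta$ decreases by at least
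\[
\frac U5-13\Bigl(\frac U{200}+U_0\Bigr)\;\ge\;\frac U8-13U_0 .
\]
Since $r\ge-\beta$, each term of $\Theta$ has magnitude $\Ot(1)$. So $|\Theta|=\Ot(n^2)$. Outside dual steps, a term changes only at a forced refresh. It follows that the values $U$ sum to $\Ot(nN)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:glue}]
The procedure maintains a state whatever its random choices. With probability at least $1/2$ it ends within the time bound and satisfies (i)--(iv). Indeed (i) holds because only solid blossoms survive a search, (ii) is Lemma~\ref{lem:violation}, and (iii) and (iv) follow from Lemma~\ref{lem:steps}. These conditions can be checked in time $\Ot(nN)$. If a run is stopped or fails the check, we start again from the given state.
\end{proof}

\section{Weighted $f$-factors}\label{sec:solve}

A \emph{solution} of an instance is a state without joints in which every edge has $s(e)\ge-8$ and every cycle edge has $s(e)\le8$. By Lemma~\ref{lem:dual} its factor satisfies
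\begin{equation}\label{eq:near}
c(F)\le\OPT+16f(V).
\end{equation}
We give a recursive procedure \Solve\ that finds a solution of any feasible instance.

If $n=1$, take the $f(v)$ cheapest half-edges, and let $y(v)$ separate their costs from those of the others. Suppose $n\ge2$. In each class of parallel edges keep only the $q+3$ cheapest, where $q$ is the least demand of an end. In a solution, at most $q$ kept edges lie in $F$. By \eqref{eq:inherit}, at most two are bases, one for each end. So if edges were dropped, some kept edge is neither, and the dropped edges have at least its slack. Thus a solution of the pruned instance is a solution of the whole.

Put $g=f+1$ and $N=g(V)$. At most $3nN$ edges remain. Let $K$ be the least power of two that is at least $6\xi$, and define $L$, $A$ and $\beta$ as in Section~\ref{sec:glue}. These values stay fixed during the call. Multiply all costs by $Q=2A$, and let $C\ge1$ bound their magnitudes.

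\subsection{Splits}

The scales work on a feasible instance $G'$. Initially $G'=G$. Later scales remove a few edges and lower a few demands.

Partition the vertices into \emph{parts} of size at most $\max\{1,n/K\}$, and cut every edge of $G'$ that joins two parts. At each vertex raise the demand by $2$ and add four half-edges called \emph{guards}, two of cost $M$ and two of cost $-M$. The guards serve only to keep the duals bounded. Call the resulting instance $H$. A factor of $H$ is \emph{regular} if it contains all negative guards and no positive one. We call $H$ a \emph{$\Gamma$-split} if every factor $F'$ of $H$ satisfies
\[
c(F')+2nM\;\ge\;\begin{cases}\OPT(G')-\Gamma&\text{if $F'$ is regular,}\\ \OPT(G')+\Gamma&\text{otherwise.}\end{cases}
\]

The scale with unit $\Delta$, a power of two, starts from an $A\Delta$-split in which $\Delta$ divides $M$. The first unit is the least power of two that is at least $C$. Its split has singleton parts, halves of cost $c(e)$ and $0$, and $M=2A\Delta$. This is a split because $\OPT\le NC$, the non-guard edges of any factor cost at least $-2NC$, and $A\Delta\ge3NC$.

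A scale has four steps.
\begin{enumerate}
\item Replace each cost $c$ of $H$ by $\lfloor c/\Delta\rfloor$, and call \Solve\ on each part.
\item Delete the guards and lower the demands by $2$. Merge the halves that agree, and give every other pair a joint with dual $0$.
\item Apply Proposition~\ref{prop:glue}.
\item If $\Delta>1$, set the remaining joints aside. That is, remove their edges from $G'$, and lower the demand by $1$ at the vertex end of each removed half that is in $F$. Construct the split for unit $\Delta/2$.
\end{enumerate}

\begin{lemma}\label{lem:start}
Step 1 yields a regular factor, and $|y(v)|+Z(v)\le M/\Delta+8$ for every $v$. Step 2 yields a state that satisfies the hypotheses of Proposition~\ref{prop:glue}.
\end{lemma}

\begin{proof}
Each part is feasible because $G'$ is. The demands of $H$ sum to at most $2N$. So by \eqref{eq:near} and the rounding, the union of the returned factors is within $34N\Delta<A\Delta$ of the optimum of $H$. That optimum is at most $\OPT(G')-2nM$. Hence the union is regular. At each vertex some guard of each sign is not a base. The slacks of these two guards are $M/\Delta\pm y(v)-Z(v)\ge-8$, which gives the bound on the duals.

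The slack of a merged edge is the sum of the slacks of its halves, so it is at least $-16=-\tau(e)$. All blossoms lie within parts. Rounding lowers the cost of a factor without guards by at most $N$ units, and never raises it. So for the rounded costs, every factor of the cut graph costs at least $\OPT-A-N\ge\OPT-2A$.
\end{proof}

\begin{lemma}\label{lem:next}
Step 4 can construct an $(A\Delta/2)$-split, with guard cost $M'\le M+3A\Delta$, in time $\Ot(nN)$.
\end{lemma}

\begin{proof}
After the removals $F$ is a factor of the new $G'$. So $G'$ is feasible and $c(F)\ge\OPT(G')$. Regard each blossom as a set of vertices with at most one base. Take the maximal blossoms and the remaining vertices as the parts. They are small enough by (i).

Compute slacks from the current duals and the true costs $c/\Delta$. By (ii), each slack is at least $-\tau(e)-\beta-2$, apart from errors that sum to at most $P$. Cut each edge $uv$ between parts, letting the halves inherit its signs. The slacks of the halves sum to that of $uv$. Divide the cost so that the half at $u$ has slack $-\tau(u)$. Both halves then have integer costs and obey the same lower bound on slack. Put $M'=\Delta\,(A+\max_v(|y(v)|+Z(v)))$ and add the negative guards to $F$. Every guard has slack at least $A$.

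Let $F'$ be any factor of the new $H$, and apply \eqref{eq:identity} to $J=F\oplus F'$. Every vertex has $\chi(v,J)=0$. As in Lemma~\ref{lem:dual}, parity gives $\chi(B,J)\ge0$ for every $B$. At most $2g(v)$ non-guard edges of $J$ meet $v$. Hence $(c(F')-c(F))/\Delta$ is at least $-\Err$, and is at least $A-\Err$ if $F'$ is not regular. By (iii) this is the required split. The bound on $M'$ follows from Lemma~\ref{lem:start} and (iv).
\end{proof}

\subsection{Completing the solution}

After the scale with $\Delta=1$, change each cost by at most $\tau(e)+\beta$ to make the state exact. Restore the joints that were set aside, with their old membership in $F$ and the corresponding demands. Their halves get costs $c(e)$ and $0$ and are not bases. Giving each such joint the dual $-C-\max_v(|y(v)|+Z(v))$ keeps the state exact. Each scale leaves at most $2LK$ joints, so there are $\Ot(1)$ joints in all. Resolve them by Lemma~\ref{lem:exact}.

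We now have an exact state without joints for $G$. There were at most $N$ exact searches. So the cost of each edge or half has changed by at most $\Err+N\le A$, and each edge cost is within $Q=2A$ of its true scaled value.

It remains to undo the scaling. For a blossom $B$ let $\bar y(B)$ be the sum of the duals of $B$ and the blossoms containing it. Replace each $y(v)$ by $\lfloor y(v)/Q\rfloor$ and each $\bar y(B)$ by $\lfloor\bar y(B)/Q\rfloor$. Blossom duals stay nonnegative. By \eqref{eq:inherit}, the blossom terms at one end of an edge sum, up to sign, to one value $\bar y$ or to the difference of two. So each end contributes a rounding error of less than $2$ to the slack. The cost contributes an error of at most $1$. Hence we have a solution, and \Solve\ returns it.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Form the feasible instance of Section~\ref{sec:defs}, multiply its costs by $16f(V)+1$, and call \Solve. By \eqref{eq:near} the factor returned is optimal.

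We first bound the numbers. By Lemma~\ref{lem:next}, $M=O(AC)$ in every scale, and the costs of halves are $O(AC)$ as well. So the cost bound grows by a factor $O(A^2)$ from a call to its recursive calls. By Lemmas~\ref{lem:start}, \ref{lem:steps} and~\ref{lem:exact}, all other numbers in a call are at most $\mathrm{poly}(N)\,C$. The recursion has depth at most $\log_2n$, and each level raises the demands by at most $2$. So $N=O(\phi\log\phi)$ in every call. None of these bounds depends on $K$. Thus we may take $\xi=O(\log W+\log^2\phi)$, and a call has at most $\xi$ scales.

Charge the pruning, and the calls on single vertices, to the caller. By Proposition~\ref{prop:glue} and Lemma~\ref{lem:exact}, a call then takes expected time $\Ot(nN)$ outside its recursive calls. In one scale the other recursive calls have $n_i\le n/K$ and $\sum_iN_i\le3N$. Over all scales,
\[
\sum_in_iN_i\le\xi\cdot\frac nK\cdot3N\le\frac{nN}2 .
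\]
So the sum of $nN$ over all calls is at most twice its value for the first call. Reading and pruning the input takes time $\Ot(m)$. The total is $\Ot(m+n\phi)$.
\end{proof}

\section{Shortest paths}\label{sec:paths}

Edge weights are \emph{conservative} if no cycle has negative weight.

\begin{corollary}
In a connected simple undirected graph with conservative integer weights, the distances from a vertex $t$ to all vertices can be found in expected time $\Ot(n^2)$.
\end{corollary}

\begin{proof}
Following \cite{GS}, put a loop of cost $0$ at every vertex and let $f\equiv2$. If the demands of $t$ and $v$ are lowered to $1$, a factor consists of a $tv$-path together with disjoint cycles and loops. Its minimum cost is the distance from $t$ to $v$.

Remove the loops as in Section~\ref{sec:defs}. The instance is feasible without half-edges. Multiply the costs by a large multiple of $n$, and run \Solve\ up to its exact state. Add a vertex $t'$ of demand $1$ and an edge $tt'$ of cost $0$. Cut this edge at a joint $j$, with only the half at $t'$ in $F$. Choose $y(j)$ and $y(t')$ so that both halves have slack $0$. Run the search of Lemma~\ref{lem:exact} from $j$. There is no half-edge and no other joint, so it cannot augment. After time $\Ot(n^2)$ it has no eligible edge and no inner blossom.

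Fix $v\ne t$, and imagine adding a half-edge at $v$ of cost $y(v)+Z(v)$. Its slack is $0$. The instance is now feasible, and by parity every factor uses this half-edge. The half-edge must be eligible, since otherwise unboundedly many dual steps would contradict Lemma~\ref{lem:dual}. Processing it would give an exact state without joints, whose factor costs $c(F)+\age(j)$ by \eqref{eq:identity}. So, apart from the cost changes made by the algorithm, the scaled distance to $v$ is
\[
c(F)+\age(j)-y(v)-Z(v).
\]
A factor has $O(n)$ edges, and each cost has changed by at most $Q+1$. So rounding recovers the exact distances.
\end{proof}

The combinatorial procedures of \cite[Sections 8--10]{GS} turn these distances into the generalized shortest-path tree of that paper within the same time bound.

\section{Conclusions and open problems}\label{sec:open}

Maximum weight $f$-factors can be found in time $\Ot(m+n\phi)$. Up to logarithmic factors this settles the problem in terms of $n$ and $\phi$ for multigraphs, and settles weighted matching on dense graphs. The following questions remain open.

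$\bullet$ Can a maximum weight perfect matching be found in time $m^{1+o(1)}$ for polynomially bounded weights? For $m\le n^{3/2}$ the best bound is still $\Ot(m\sqrt n)$. Even time $\Ot(m+n^{3/2})$ would be new.

$\bullet$ Can the dependence on $\phi$ be made logarithmic for simple graphs and for $b$-matching? The tolerance of a vertex $v$ is paid for $f(v)$ times in our analysis. As a result the bound of \cite{DHZ} remains better for simple graphs with large demands.

$\bullet$ Is there a deterministic algorithm for weighted matching with time $n^{2+o(1)}$?

\begin{thebibliography}{99}\small

\bibitem{BBST} A.~Bernstein, J.~Blikstad, T.~Saranurak, and T.-W. Tu. Maximum flow by augmenting paths in $n^{2+o(1)}$ time. In \emph{Proc.\ FOCS}, 2024.

\bibitem{BBN} A.~Bernstein, J.~van den Brand, M.~Probst Gutenberg, D.~Nanongkai, T.~Saranurak, A.~Sidford, and H.~Sun. Fully-dynamic graph sparsifiers against an adaptive adversary. In \emph{Proc.\ ICALP}, 2022. arXiv:2004.08432.

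\bibitem{BLN} J.~van den Brand, Y.~T. Lee, D.~Nanongkai, R.~Peng, T.~Saranurak, A.~Sidford, Z.~Song, and D.~Wang. Bipartite matching in nearly-linear time on moderately dense graphs. In \emph{Proc.\ FOCS}, 2020.

\bibitem{CKL} L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, and S.~Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. In \emph{Proc.\ FOCS}, 2022.

\bibitem{CGS} M.~Cygan, H.~N. Gabow, and P.~Sankowski. Algorithmic applications of Baur-Strassen's theorem: shortest cycles, diameter and matchings. In \emph{Proc.\ FOCS}, 2012.

\bibitem{DHZ} R.~Duan, H.~He, and T.~Zhang. A scaling algorithm for weighted $f$-factors in general graphs. In \emph{Proc.\ ICALP}, 2020. arXiv:2003.07589.

\bibitem{DPS} R.~Duan, S.~Pettie, and H.-H. Su. Scaling algorithms for weighted matching in general graphs. \emph{ACM Trans.\ Algorithms}, 14(1), 2018.

\bibitem{Ed} J.~Edmonds. Maximum matching and a polyhedron with 0,1-vertices. \emph{J. Res.\ Nat.\ Bur.\ Standards}, 69B:125--130, 1965.

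\bibitem{G18} H.~N. Gabow. Data structures for weighted matching and extensions to $b$-matching and $f$-factors. \emph{ACM Trans.\ Algorithms}, 14(3), 2018.

\bibitem{G20} H.~N. Gabow. A weight-scaling algorithm for $f$-factors of multigraphs. arXiv:2010.01102, 2020.

\bibitem{GS} H.~N. Gabow and P.~Sankowski. Algebraic algorithms for $b$-matching, shortest undirected paths, and $f$-factors. In \emph{Proc.\ FOCS}, 2013. arXiv:1304.6740.

\bibitem{GT} H.~N. Gabow and R.~E. Tarjan. Faster scaling algorithms for general graph-matching problems. \emph{J. ACM}, 38(4):815--853, 1991.

\bibitem{GK} A.~V. Goldberg and A.~V. Karzanov. Path problems in skew-symmetric graphs. \emph{Combinatorica}, 16:353--382, 1996.

\bibitem{HJS} B.~Haeupler, Y.~Jiang, and T.~Saranurak. Combinatorial minimum cost flow in almost-linear time on dense graphs. arXiv:2610.32556, 2026.

\bibitem{LLZ} G.~Z. Li, J.~Li, and J.~Zhang. Maximum cardinality matching in $n^{2+o(1)}$ time. arXiv:2610.40591, 2026.

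\bibitem{Li} J.~Li. Balancing weights, directed sparsification, and augmenting paths. arXiv:2604.14633, 2026.

\bibitem{OAI} OpenAI. Almost-linear-time maximum-cardinality matching in general graphs. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{Pet} S.~Pettie. A simple reduction from maximum weight matching to maximum cardinality matching. \emph{Inform.\ Process.\ Lett.}, 112(23):893--898, 2012.

\bibitem{SW} T.~Saranurak and D.~Wang. Expander decomposition and pruning: faster, stronger, and simpler. In \emph{Proc.\ SODA}, 2019. arXiv:1812.08958.

\end{thebibliography}
\end{document}
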